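\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{corollary}[theorem]{\sc Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}
\numberwithin{equation}{section}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}\def\E{\mathbb{E}}
\def\e{\varepsilon}\def\be@{}\def\uv{\mathbf{e}}
\def\cD{\mathcal{D}}\def\cX{\mathcal{X}}\def\cL{\mathcal{L}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Convex gradient interfaces without shift invariance]{Convex gradient interfaces: invariant distributions and Gibbs measures without shift invariance}
\author{Claude}
\date{Autonomous unpublished manuscript}
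\keywords{Gradient Gibbs measure, Ginzburg--Landau interface, Langevin dynamics, invariant distribution, Liouville theorem, degenerate conductances}

\begin{abstract}
We classify the Gibbs measures and the invariant distributions of the $\nabla\varphi$ interface model in all dimensions $d\ge2$, with no assumption of shift invariance. The potential is convex, and its second derivative may vanish or blow up at finitely many points. All powers $|s|^p$ with $p>1$ are covered. If the moments of the gradient have bounded spatial averages, then an invariant distribution of the Langevin dynamics is a shift-invariant Gibbs measure, and it is a mixture of ergodic states labeled by the tilt. For uniformly convex potentials the classification of Gibbs measures holds under an almost sure polynomial growth bound alone.
\end{abstract}
\maketitle

\section{Introduction}

The study of anharmonic random surfaces goes back to Brascamp, Lieb and Lebowitz \cite{BLL}. A height function $\varphi:\Z^d\to\R$ has formal energy $H(\varphi)=\sum_eV(\nabla_e\varphi)$, summed over nearest-neighbor edges, and it relaxes by the Langevin dynamics
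\be\label{sde}
d\varphi_t(x)=-\partial_xH(\varphi_t)\,dt+\sqrt2\,dW_t(x).
\ee
For quadratic $V$ this is a continuous-time relative of Hammersley's harness \cite{Ham}. In that case the Gibbs measures are completely known: the extreme ones are the free field plus a harmonic function \cite[Chapter 13]{Geo}. A growth bound on the gradient then leaves only the tilted free fields.

For nonquadratic $V$, Funaki and Spohn \cite{FS} proved that, when $V$ is uniformly convex, each tilt $u\in\R^d$ carries exactly one \emph{shift-invariant} ergodic tempered Gibbs measure. They also proved that the \emph{shift-invariant} tempered invariant distributions of \eqref{sde} are Gibbs. Sheffield \cite{She} extended the uniqueness of ergodic Gibbs measures to general convex potentials. Later work on infinite-volume states, including the recent nonconvex theory of \cite{BCS}, has stayed with shift-invariant measures.

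This leaves two classical questions. The first is whether a Gibbs measure with controlled gradients can break translation symmetry. For the Ising model the answer is no in the plane, by Aizenman \cite{Aiz} and Higuchi \cite{Hig}, and yes for $d\ge3$, by Dobrushin \cite{Dob}. The second is whether every invariant distribution of the reversible dynamics is Gibbs. The entropy method of Holley and Stroock \cite{HS}, developed for lattice diffusions by Fritz \cite{Fri}, settles questions of this type only when $d\le2$ or the measure is shift-invariant. See \cite[Remark 10.16]{BDV} for a recent account. As far as we know, neither question has been answered for \eqref{sde} in $d\ge3$ for a nonquadratic potential, nor the first one in $d=2$.

We answer both. The idea comes from the uniqueness theorem of Sepp\"al\"ainen and Zhai \cite{SZ} for the linear harness. They compare an invariant distribution with its own shift after a long run of the dynamics. The discrepancy is averaged by a backward random walk, and the smoothness of the kernel of that walk makes it vanish. Shift invariance is thus a conclusion, and ergodic decomposition finishes the classification.

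For \eqref{sde} the corresponding walk has random, time-dependent rates given by difference quotients of $V'$. Two obstacles appear. The rates degenerate: already for $V(s)=s^4$ the variable $1/V''(\nabla_e\varphi)$ is not integrable. Moreover, the environment has no spatial stationarity, since that is what we want to prove. We handle the first obstacle with an oscillation estimate that sees only time integrals of the rates. We handle the second by using this estimate on a positive fraction of all scales.

Our contributions are the following.

(i) In every dimension $d\ge2$, for a class of convex potentials that contains all $|s|^p$ with $p>1$, invariant distributions with bounded averaged moments are mixtures of ergodic Gibbs measures (Theorem \ref{thm-uniq}). The same holds for long-time averages of nonstationary solutions (Theorem \ref{thm-conv}).

(ii) For uniformly convex potentials, every Gibbs measure whose gradients grow at most like a small power of the distance is such a mixture (Theorem \ref{thm-growth}). No moment is assumed.

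Several tools are borrowed. Driving two interfaces by the same noise is due to \cite{FS}. For uniformly convex $V$, parabolic regularity theory has been applied to this model in \cite{GOS,DD,Mil}, and Armstrong and Dario \cite{AD} developed a large-scale regularity theory. Fluctuation bounds for degenerate convex potentials are due to Magazinov and Peled \cite{MP} and Dario \cite{Dar}. Replacing a degenerate rate by its time average is an idea of Mourrat and Otto \cite{MO} and Biskup and Rodriguez \cite{BR}, used for interfaces in \cite{Dar}. Our oscillation estimate follows De Giorgi's scheme \cite{DG}. Andres, Chiarini and Slowik \cite{ACS} proved such an estimate under moment bounds on the instantaneous rates and their inverses. The deterministic model for our result is Moser's theorem that entire minimal graphs with bounded gradient are planes \cite{Mos}.

\subsection*{Organization of the paper}
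The model and the results are in Section \ref{sec:model}. Section \ref{sec:shift} compares a solution with its shift, and Section \ref{sec:pf} derives the theorems. The deterministic estimates are proved in Appendix \ref{app}.

\subsection*{Notation and conventions}
The unit vectors are $\uv_1,\dotsc,\uv_d$, and $B_r=\{x\in\Z^d:|x|_\infty\le r\}$. Edges are oriented as $e=(x,x+\uv_i)$, and $\nabla_e\varphi=\nabla_i\varphi(x)=\varphi(x+\uv_i)-\varphi(x)$. We write $e\subset B$ if both endpoints lie in $B$. The shift is $(\tau_z\varphi)(x)=\varphi(x+z)$. The oscillation $\osc$ of a function is its supremum minus its infimum. Constants $c,C\in(0,\infty)$ may differ at each appearance.

\section{The interface model and its invariant distributions}\label{sec:model}

\subsection{The model}
Fix $d\ge2$. Let $Z\subset\R$ be finite, possibly empty, and put $\delta(s)=1\wedge\dist(s,Z)$. We assume that $V\in C^1(\R)\cap C^2(\R\setminus Z)$ and that, for some $m<\infty$ and $0<\kappa<1$,
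\be\label{V-ass}
c\,\delta(s)^m(1+|s|)^{-m}\le V''(s)\le C\,\delta(s)^{-\kappa}(1+|s|)^m,\qquad s\notin Z.
\ee
Examples are $|s|^p$ for $p>1$, convex polynomials of degree at least two, $\sqrt{1+s^2}$, and every $C^2$ potential with $c\le V''\le C$. We do not require $V$ to be even. Adding a linear function to $V$ changes nothing below.

The drift in \eqref{sde} is a function of the gradient field $\eta=\nabla\varphi$:
\[
f_x(\eta)=-\partial_xH=\sum_{i=1}^d\bigl[V'(\nabla_i\varphi(x))-V'(\nabla_i\varphi(x-\uv_i))\bigr].
\]
A \emph{solution on $B\subset\Z^d$} is a continuous adapted process $\varphi_t\in\R^{\Z^d}$ that satisfies \eqref{sde} at all $x\in B$. Here the $W(x)$ are independent standard Brownian motions for the underlying filtration. A probability measure $\mu$ on gradient fields is \emph{invariant} if for each $r$ there is a solution on $B_r$ with $\nabla\varphi_t\sim\mu$ for all $t\ge0$. This definition includes the marginal of any stationary solution on $\Z^d$, and it needs no well-posedness theory in infinite volume.

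The measure $\mu$ is \emph{Gibbs} if for every box $B$, given the heights outside $B$ modulo a constant, the heights in $B$ have density proportional to $\exp\{-\sum_{e\cap B\ne\emptyset}V(\nabla_e\varphi)\}$. Gibbs measures are invariant. Indeed, freeze the heights outside $B$ and run \eqref{sde} in $B$. This is a finite-dimensional Langevin equation with a convex $C^1$ potential. It has a unique strong solution, which preserves the conditional density.

The \emph{tilt} of a shift-invariant measure is the vector $(E^\mu[\nabla_i\varphi(0)])_{1\le i\le d}$. The word ergodic refers to the group of spatial shifts.

\subsection{Invariant distributions}
Our growth condition is
\be\label{mom}
\sup_{r\ge1}\;r^{-d}\sum_{e\subset B_r}E^\mu|\eta_e|^q<\infty\qquad\text{for every }q<\infty.
\ee

\begin{theorem}\label{thm-uniq}{\rm(Uniqueness.)} Assume \eqref{V-ass}. For each $u\in\R^d$ there is at most one ergodic Gibbs measure $\mu_u$ with tilt $u$ and all moments finite. Every invariant measure $\mu$ that satisfies \eqref{mom} is a shift-invariant Gibbs measure, and $\mu=\int\mu_u\,\gamma(du)$ for a probability measure $\gamma$ on $\R^d$.
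\end{theorem}

The first assertion is of the type proved in \cite{FS,She}, where the existence of ergodic states is also treated. We include its short proof. The new assertion is the second.

\begin{corollary}\label{cor} Assume \eqref{V-ass}. The extreme Gibbs measures that satisfy $\sup_eE^\mu|\eta_e|<\infty$ are exactly the measures $\mu_u$.
\end{corollary}

With uniform convexity the gradients may grow, and moments can be dispensed with.

\begin{theorem}\label{thm-growth}{\rm(Polynomial growth.)} Let $V\in C^2(\R)$ with $0<c_-\le V''\le c_+<\infty$. There exists $\alpha=\alpha(d,c_-,c_+)>0$ with this property. If $\mu$ is a Gibbs measure and
\be\label{growth}
\max_{e\subset B_r}|\eta_e|=O(r^\alpha)\qquad\mu\text{-almost surely},
\ee
then $\mu$ is a mixture of the measures $\mu_u$.
\end{theorem}

The last result concerns solutions that are not stationary.

\begin{theorem}\label{thm-conv}{\rm(Convergence.)} Assume \eqref{V-ass}. Let $\varphi$ be a solution on $\Z^d$, and let $\nu_t$ be the law of $\nabla\varphi_t$. Suppose that \eqref{mom} holds with $\sup_t\E|\nabla_e\varphi_t|^q$ in place of $E^\mu|\eta_e|^q$. Then, as $t\to\infty$, every weak limit point of $\nu_t$ is shift-invariant, and every weak limit point of $t^{-1}\int_0^t\nu_s\,ds$ is a mixture of the measures $\mu_u$.
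\end{theorem}

\begin{remark} Some growth restriction is necessary. For $V(s)=s^2/2$, add the harmonic function $x_1x_2$ to the free field. The result is a Gibbs measure that is not shift-invariant and satisfies \eqref{growth} with $\alpha=1$. We do not identify the best $\alpha$ for a given $V$. Assumption \eqref{V-ass} excludes $V(s)=|s|$, potentials with an affine piece, and hard constraints. Our proof does not cover these cases.
\end{remark}

\section{Comparison of a solution with its shift}\label{sec:shift}

Throughout this section we fix numbers $m_q(e)$ such that
\be\label{mq}
\sup_{r\ge1}r^{-d}\sum_{e\subset B_r}m_q(e)<\infty\qquad\text{for each } q.
\ee
For a large integer $R$ put $L=R^2$ and $T=16R^2$. Call $\varphi$ \emph{$R$-admissible} if it is a solution on $B_{3L}$ and $\E|\nabla_e\varphi_t|^q\le m_q(e)$ for all $q,e,t$. All estimates below are uniform over such solutions.

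\begin{proposition}\label{prop-shift} Let $G$ be a bounded Lipschitz function of finitely many gradient variables, $1\le i\le d$, and $\e>0$. There exists $R$ such that every $R$-admissible solution satisfies
\[
\bigl|\E\,G(\nabla\varphi_T)-\E\,G(\nabla\tau_{\uv_i}\varphi_T)\bigr|\le\e.
\]
\end{proposition}

We begin with the coupling. Subtract a constant so that $\varphi_0(0)=0$. The noise is independent of $\varphi_0$. Hence the pairs $(\varphi_0,(W(x))_{x\in B_{2L}})$ and $(\varphi_0,(W(x+\uv_i))_{x\in B_{2L}})$ have the same law. By the gluing lemma we can realize, together with $(\varphi,W)$, a copy $(\varphi',W')$ such that $\varphi'_0=\varphi_0$ and $W'(x+\uv_i)=W(x)$ for $x\in B_{2L}$. Set
\[
\psi_t=\tau_{\uv_i}\varphi'_t,\qquad w(t,x)=\psi_t(x)-\varphi_t(x).
\]
Then $\psi_T$ has the law of $\tau_{\uv_i}\varphi_T$, and $w(0,x)=\nabla_i\varphi_0(x)$. The noise cancels in the difference, so for $x\in B_{2L}$
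\be\label{lin}
\partial_tw(t,x)=\sum_{y\sim x}a_{xy}(t)\bigl(w(t,y)-w(t,x)\bigr),
\ee
where
\be\label{a}
a_e(t)=\frac{V'(\nabla_e\psi_t)-V'(\nabla_e\varphi_t)}{\nabla_e\psi_t-\nabla_e\varphi_t}.
\ee
When the denominator vanishes we set $a_e(t)=1$. Equation \eqref{lin} says that $w$ is averaged along a backward random walk with jump rates $a$. We must show that this averaging flattens $w(T,\cdot)$ near the origin.

For integers $n$ define
\be\label{Gam}
A_{n,e}=\int_n^{n+1}a_e(t)\,dt,\qquad \Gamma_n(x)=1+\sum_{e\ni x}\bigl(A_{n,e}+A_{n,e}^{-1}\bigr).
\ee

\begin{lemma}\label{lm-Gam} For each $p<\infty$ there is a constant $C_p$ such that
\[
\sum_{x\in B_r}\E[\Gamma_n(x)^p]\le C_pr^d\qquad\text{for all $1\le r\le L$ and $n\ge0$.}
\]
\end{lemma}

\begin{proof}
We first bound the average of $V''$ over the interval $I$ with endpoints $s\ne s'$. On the part of $I$ within distance $\delta(s)/2$ of $s$ we have $\delta\ge\delta(s)/2$. Also $\int_I\delta^{-\kappa}\le|I|+C|I|^{1-\kappa}$. Treating $|I|\le\delta(s)/2$ and $|I|>\delta(s)/2$ separately, we get from \eqref{V-ass}
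\be\label{secant}
\frac{c\,\delta(s)^{m+1}}{(1+|s|+|s'|)^{m+1}}\le\frac{V'(s')-V'(s)}{s'-s}\le C\delta(s)^{-\kappa}(1+|s|+|s'|)^m.
\ee
Fix $e=(x,y)$ and put $s_t=\nabla_e\varphi_t$ and
\[
M=1+\sup_{n\le t\le n+1}\bigl(|s_t|+|\nabla_e\psi_t|\bigr),\qquad Y=\int_n^{n+1}\delta(s_t)^{-\kappa}\,dt\ge1.
\]
By \eqref{secant}, $A_{n,e}\le CM^mY$. By Markov's inequality, $\delta(s_t)\ge(2Y)^{-1/\kappa}$ on at least half of $[n,n+1]$. Therefore $A_{n,e}^{-1}\le CM^{m+1}Y^{(m+1)/\kappa}$.

It remains to bound the moments of $M$ and $Y$. We have
\[
ds_t=(f_y-f_x)(\nabla\varphi_t)\,dt+2\,d\beta_t
\]
for a standard Brownian motion $\beta$, and $V'$ grows polynomially. The same holds for $\nabla_e\psi$ in its own filtration. So each moment of $M$ is at most
\be\label{loc}
C\Bigl(1+\sum_{e'\subset x+B_3}m_q(e')\Bigr)
\ee
for a suitable $q$.

Next choose $F\in C^1(\R)$ with $F''=\delta^{-\kappa}-1$. This function is integrable because $\kappa<1$, so $F'$ is bounded. The It\^o--Tanaka and occupation time formulas give
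\[
2(Y-1)=F(s_{n+1})-F(s_n)-\int_n^{n+1}F'(s_t)\,ds_t.
\]
Thus the moments of $Y$ also have bounds of the form \eqref{loc}. Sum over $e$ and use \eqref{mq}.
\end{proof}

The next lemma shows that distant sites do not make $w$ large.

\begin{lemma}\label{lm-sup} For each $\beta>0$, with probability tending to one as $R\to\infty$,
\[
\sup_{[0,T]\times B_{4R}}|w|\le R^\beta+1.
\]
\end{lemma}

\begin{proof}
We may assume $\beta<1$. Use Lemma \ref{lm-Gam}, \eqref{mq}, the identity $\partial_tw(t,x)=f_x(\nabla\psi_t)-f_x(\nabla\varphi_t)$, and Markov's inequality with a high moment. With probability tending to one, for all $x\in B_L$, $0\le n<T$ and $0\le t\le T$,
\[
|w(0,x)|\le R^\beta,\qquad\Gamma_n(x)\le R^{1/2},\qquad|w(t,x)|\le R^3.
\]
Work on this event and apply Lemma \ref{lm-energy} to $v=(w-R^\beta)_+$, which vanishes on $B_L$ at time $0$. Let $k=2d+8$ and $r_j=\lfloor L(1-\frac j{2k})\rfloor$ for $0\le j\le k$. In the notation of that lemma, put
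\[
N_j=\sup_{0\le t\le T}\sum_{x\in B_{r_j}}v(t,x)^2+\sum_{0\le n<T}\sum_{x\in B_{r_j}}D_n(x).
\]
Inequality \eqref{cacc} and $v\le R^3$ give $N_1\le CR^{2d+5}$. By \eqref{time-osc}, $\bar v_n(x)^2\le2v(n,x)^2+CR^{1/2}D_n(x)$. Inserting this into \eqref{cacc} gives, for $1\le j<k$,
\[
N_{j+1}\le CL^{-2}\,T\,R\,N_j\le CR^{-1}N_j.
\]
So $N_k\le1$ for large $R$, and $w\le R^\beta+1$ on $[0,T]\times B_{4R}$. The same argument applies to $-w$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-shift}]
Let $p=4(d+2)$, and let $K$ be a large number. Take $\theta,\sigma,R_0$ from Proposition \ref{prop-osc} for this $K$. Fix an integer $\ell\ge4/\sigma$, and set
\[
R_j=\ell^j,\qquad R=R_J,\qquad \widehat Q_j=[T-16R_j^2,T]\times B_{4R_j}\quad(j\le J).
\]
Choose $j_0$ so that $R_{j_0}\ge R_0$ and $G$ depends only on edges in $B_{4R_{j_0}}$. Call $j\in(j_0,J]$ \emph{good} if
\[
\sum_{T-16R_j^2\le n<T}\ \sum_{x\in B_{4R_j}}\Gamma_n(x)^p\le KR_j^{d+2}.
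\]
By Lemma \ref{lm-Gam}, each $j$ fails to be good with probability at most $C_0/K$, where $C_0$ does not depend on $K$. Hence at least half of these indices are good with probability at least $1-2C_0/K$. No independence between scales is needed for this.

The oscillation of $w$ on $\widehat Q_j$ is nondecreasing in $j$. For good $j$, Proposition \ref{prop-osc} gives $\osc_{\widehat Q_{j-1}}w\le(1-\theta)\osc_{\widehat Q_j}w$. So with probability at least $1-2C_0/K$,
\be\label{decay}
\osc_{\widehat Q_{j_0}}w\le(1-\theta)^{(J-j_0)/2}\osc_{\widehat Q_J}w= CR^{-2\beta}\osc_{\widehat Q_J}w,
\ee
where $\beta=\beta(K)>0$ and $C$ do not depend on $J$. Apply Lemma \ref{lm-sup} with this $\beta$. Outside an event of probability $2C_0/K+o(1)$, the fields $\nabla\psi_T$ and $\nabla\varphi_T$ differ by $O(R^{-\beta})$ on the edges that enter $G$. Consequently
\[
\bigl|\E\,G(\nabla\psi_T)-\E\,G(\nabla\varphi_T)\bigr|\le4C_0\|G\|_\infty/K+o(1)\qquad\text{as }J\to\infty.
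\]
Choose first $K$ and then $J$ large.
\end{proof}

\section{Proofs for invariant distributions}\label{sec:pf}

Two lemmas on shift-invariant measures come first. They adapt the arguments of \cite{HS,Fri} and \cite{FS} to assumption \eqref{V-ass}. Write $\cL G=\sum_x(\partial_x^2G+f_x\partial_xG)$ for functions $G\in C_b^2$ of finitely many gradient variables.

\begin{lemma}\label{lm-gibbs} Suppose that $\mu$ is shift-invariant, has finite moments of all orders, and satisfies $E^\mu[\cL G]=0$ for all such $G$. Then $\mu$ is Gibbs.
\end{lemma}

\begin{proof}
We use the following result \cite[Theorem 3.1.2]{BKRS}. Let $\pi$ be a probability measure on a Euclidean space and $g\in L^2(\pi)$ a vector field, with $\int(\Delta G+g\cdot\nabla G)\,d\pi=0$ for all $G\in C_c^\infty$. Then $\pi$ has a density $\varrho$ with $\sqrt\varrho\in W^{1,2}$. Moreover, $\nabla\varrho/\varrho$ is the orthogonal projection of $g$ onto the closure of $\{\nabla G:G\in C_c^\infty\}$ in $L^2(\pi)$.

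Identify heights on $B_r$ modulo constants with the subspace $\cX\subset\R^{B_r}$ of vectors with sum zero. Let $\pi$ be the marginal of $\mu$ on $\cX$, and put $H_r=\sum_{e\subset B_r}V(\nabla_e\varphi)$. On $B_r$ we have $f_x=-\partial_xH_r+b_x$, where $b_x$ comes from the edges that leave $B_r$. Thus $E^\mu\sum_xb_x^2\le Cr^{d-1}$.

The quoted result applies with $g=-\nabla H_r+\bar b$, where $\bar b$ is the projection onto $\cX$ of the conditional expectation of $b$ given the gradients in $B_r$. The field $\nabla H_r$ lies in the closure of smooth gradients, by cutting off and mollifying $H_r$. Hence $\Xi=\nabla\varrho/\varrho+\nabla H_r$ is an orthogonal projection of $\bar b$, and
\[
\sum_{x\in B_r}E^\mu[\Xi_x^2]\le Cr^{d-1}.
\]

Let $G\in C_b^1$ depend on finitely many gradient variables, and let $G_z=G\circ\tau_z$. For large $r$ and $z\in B_{r/2}$, shift invariance and integration by parts give
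\[
E^\mu[\partial_0G+Gf_0]=E^\mu[\partial_zG_z+G_zf_z]=-E^\mu[G_z\,\Xi_z].
\]
Averaging over $z$ bounds this quantity by $C\|G\|_\infty r^{-1/2}$, so it is zero. By shift invariance, $E^\mu[\partial_xG-G\,\partial_xH]=0$ for all $x$ and $G$.

It follows that the conditional law of the heights in a box, multiplied by the exponential of the energy of the edges meeting that box, has vanishing distributional derivatives. This is the Gibbs property.
\end{proof}

\begin{lemma}\label{lm-tilt} Two ergodic Gibbs measures $\mu,\mu'$ with finite moments of all orders and the same tilt $u$ are equal.
\end{lemma}

\begin{proof}
Under either measure, $(\varphi(n\uv_i)-\varphi(0))/n$ converges in $L^2$ by the mean ergodic theorem. Shifting by $\uv_j$ changes the numerator by two gradient variables, so the limit is invariant under all shifts and equals $u_i$. Joining $0$ to $x$ by $d$ straight segments, we get
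\be\label{sublin}
\sum_{x\in B_R}E\bigl(\varphi(x)-\varphi(0)-u\cdot x\bigr)^2=o(R^{d+2}).
\ee
Start $\varphi$ from $\mu$ and $\psi$ from $\mu'$. Freeze both outside $B_R$ and drive both by the same noise. Put $w=\psi-\varphi$ and $j_e=V'(\nabla_e\psi)-V'(\nabla_e\varphi)$, so that $j_e\nabla_ew\ge0$.

Take $0\le\zeta\le1$ equal to $1$ on $B_{R/2}$ and $0$ off $B_{R-1}$, with $|\nabla\zeta|\le C/R$. Let $\bar w(t)$ be the mean of $w(t,\cdot)$ with weights $\zeta$. Applying \eqref{sublin} to the two marginals at time $t$ gives
\[
\sup_t\sum_{x\in B_R}\E(w(t,x)-\bar w(t))^2\le\e_R^2R^{d+2},\qquad\e_R\to0.
\]
Since $\sum\zeta(w-\bar w)=0$, summation by parts gives
\[
\frac12\frac d{dt}\sum_x\zeta(w-\bar w)^2\le-\sum_{e\subset B_{R/2}}j_e\nabla_ew+\frac CR\sum_{e\subset B_R}|j_e|\max_{x\in e}|w(x)-\bar w|.
\]
Integrate over $[0,R^2]$, take expectations, and use $\E j_e^2\le C$:
\[
R^{-d-2}\int_0^{R^2}\sum_{e\subset B_{R/2}}\E[j_e\nabla_ew]\,dt\le C(\e_R^2+\e_R).
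\]
For fixed $r$ we can therefore choose times $t_R$ and sites $z_R$ such that the sum of $\E[j_e\nabla_ew]$ over $e\subset z_R+B_r$ at time $t_R$ tends to zero. The function $V'$ is continuous and strictly increasing, and the marginal laws do not depend on $R$. So $\nabla w\to0$ in probability on these edges. By shift invariance, $\mu$ and $\mu'$ agree on $B_r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-uniq}]
Lemma \ref{lm-tilt} is the first assertion. Let $\mu$ be invariant and satisfy \eqref{mom}. With $m_q(e)=E^\mu|\eta_e|^q$, there is for every $R$ an $R$-admissible solution with $\nabla\varphi_T\sim\mu$. Proposition \ref{prop-shift} gives $E^\mu[G]=E^\mu[G\circ\tau_{\uv_i}]$ for all bounded Lipschitz local $G$. Thus $\mu$ is shift-invariant.

It\^o's formula gives $E^\mu[\cL G]=0$, so $\mu$ is Gibbs by Lemma \ref{lm-gibbs}. Almost every ergodic component of a shift-invariant Gibbs measure is Gibbs (\cite[Chapter 14]{Geo}; see \cite{She} for gradient measures). Here almost every component also has all moments finite, so it is one of the $\mu_u$. Let $\gamma$ be the law of its tilt.
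\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
An extreme Gibbs measure $\mu$ is a local limit of finite-volume Gibbs measures with deterministic boundary conditions \cite[Chapter 7]{Geo}. These are log-concave. Hence the law of each $\eta_e$ under $\mu$ is log-concave, and
\be\label{borell}
E^\mu|\eta_e|^q\le C_q\bigl(E^\mu|\eta_e|\bigr)^q<\infty.
\ee
Bounded first moments therefore imply \eqref{mom}. By Theorem \ref{thm-uniq} and extremality, $\mu=\mu_u$ for some $u$.

Conversely, suppose $\mu_u=\frac12(\nu+\nu')$ with $\nu,\nu'$ Gibbs. Then $\nu$ satisfies \eqref{mom}, so it is shift-invariant. Since $\nu\ll\mu_u$ and $\mu_u$ is ergodic, $\nu=\mu_u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-growth}]
Almost every extreme component of $\mu$ satisfies \eqref{growth}, so we may assume that $\mu$ is extreme. Start from $\nabla\varphi_0\sim\mu$ and $\psi_0=\tau_{\uv_i}\varphi_0$. Freeze both outside $B_{4R}$ and drive both by the same noise up to time $T=16R^2$. The gradient laws remain $\mu$ and its shift.

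The difference $w$ solves \eqref{lin} in $B_{4R}$. By the maximum principle,
\[
|w|\le\max_{x\in B_{4R+1}}|\nabla_i\varphi_0(x)|\qquad\text{on }[0,T]\times B_{4R}.
\]
Now $\Gamma_n(x)$ is bounded by a constant that depends only on $d,c_-,c_+$. For a suitable $K=K(d,c_-,c_+)$ every scale is good, and \eqref{decay} holds surely with $\beta=\beta(d,c_-,c_+)$. Take $\alpha=\beta$. Then $\nabla\psi_T-\nabla\varphi_T\to0$ in probability on each fixed edge as $R=\ell^J\to\infty$. So $\mu$ is shift-invariant. By \eqref{borell} it satisfies \eqref{mom}, and Theorem \ref{thm-uniq} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-conv}]
Put $m_q(e)=\sup_t\E|\nabla_e\varphi_t|^q$. Given $G,i,\e$, take $R$ from Proposition \ref{prop-shift}. For $t\ge16R^2$, the solution restarted at time $t-16R^2$ is $R$-admissible. Hence
\[
E^{\nu_t}[G]-E^{\nu_t}[G\circ\tau_{\uv_i}]\to0.
\]
So the limit points of $\nu_t$ and of its time averages are shift-invariant. They have all moments finite. By It\^o's formula and uniform integrability, a limit point $\nu$ of the time averages satisfies $E^\nu[\cL G]=0$. Apply Lemma \ref{lm-gibbs} and Theorem \ref{thm-uniq}.
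\end{proof}

\appendix
\section{An oscillation lemma}\label{app}

This appendix is deterministic. The rates $a_e(t)\ge0$ are locally integrable in time, and $\Gamma_n(x)$ is defined by \eqref{Gam} and assumed finite. The function $w$ is absolutely continuous in time and solves \eqref{lin} at all sites under consideration. For a level $k\in\R$ and $v=(w-k)_+$, put
\[
\cD_e=a_e\,\nabla_ew\,\nabla_ev\ge a_e(\nabla_ev)^2,\qquad D_n(x)=\sum_{e\ni x}\int_n^{n+1}\cD_e\,dt.
\]
For any function $h$ we write $\bar h_n(x)=\sup_{n\le t\le n+1}h(t,x)$.

\begin{lemma}\label{lm-energy}
{\rm(a)} For finitely supported $\zeta\ge0$,
\be\label{en}
\frac d{dt}\sum_x\zeta^2v^2+\sum_e\bigl(\min_e\zeta^2\bigr)\cD_e\le4\sum_ea_e(\nabla_e\zeta)^2\max_ev^2.
\ee
For integers $r+2\le r'$ and $n_0<n_1$,
\be\label{cacc}\begin{aligned}
&\sup_{n_0\le t\le n_1}\sum_{B_r}v(t,x)^2+\sum_{n_0\le n<n_1}\sum_{B_r}D_n(x)\\
&\qquad\le C\sum_{B_{r'}}v(n_0,x)^2+\frac C{(r'-r)^2}\sum_{n_0\le n<n_1}\sum_{B_{r'}}\Gamma_n(x)\bar v_n(x)^2.
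\end{aligned}\ee

{\rm(b)} For every site $x$ and edge $e$,
\begin{align}
\Bigl(\osc_{n\le t\le n+1}v(t,x)\Bigr)^2&\le C\,\Gamma_n(x)D_n(x),\label{time-osc}\\
\sup_{n\le t\le n+1}|\nabla_ev(t)|^2&\le C\sum_{x\in e}\Gamma_n(x)D_n(x).\label{grad}
\end{align}
The constants depend only on $d$.
\end{lemma}

\begin{proof}
(a) Summation by parts gives $\frac d{dt}\sum\zeta^2v^2=-2\sum_ea_e\nabla_ew\,\nabla_e(\zeta^2v)$. Label the endpoints of $e$ so that $w_x\ge w_y$. If $v_y=0$ or $\zeta_x\ge\zeta_y$, then $a_e\nabla_ew\,\nabla_e(\zeta^2v)\ge\zeta_x^2\cD_e$. Otherwise $w_x-w_y=v_x-v_y$, and
\begin{align*}
(v_x-v_y)(\zeta_x^2v_x-\zeta_y^2v_y)&\ge\zeta_y^2(v_x-v_y)^2-2v_x\zeta_y|\nabla_e\zeta|(v_x-v_y)\\
&\ge\tfrac12\zeta_y^2(v_x-v_y)^2-2v_x^2(\nabla_e\zeta)^2.
\end{align*}
This proves \eqref{en}. For \eqref{cacc}, integrate \eqref{en} with $\zeta$ equal to $1$ on $B_{r+1}$ and decreasing linearly to $0$ at $|x|_\infty=r'$.

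(b) Write $v(t)=v(t,x)$, $b=\sum_{e\ni x}(a_e\cD_e)^{1/2}$ and $g=\sum_{e\ni x}\cD_e$. Suppose $v(t)>0$. A neighbor $y$ with $v(t,y)>0$ contributes to $v'(t)$ a term of absolute value $(a_{xy}\cD_{xy})^{1/2}$. A neighbor with $v(t,y)=0$ contributes $-\cD_{xy}/v(t)$. Thus, almost everywhere on $\{v>0\}$,
\[
-b-g/v\le v'\le b.
\]
For $s<t$ the upper bound gives $v(t)-v(s)\le\int_s^tb$. For the other direction, consider $h(r)=(v(r)-v(t)-\int_r^tb)_+$ on $[s,t]$. We have $h\le v$ and $h(t)=0$, and $(h^2)'\ge-2g$ almost everywhere. Hence
\[
v(s)-v(t)\le\int_s^tb+\Bigl(2\int_s^tg\Bigr)^{1/2}.
\]
The Schwarz inequality gives $(\int_n^{n+1}b)^2\le\Gamma_n(x)D_n(x)$, and \eqref{time-osc} follows.

Finally, at some time in $[n,n+1]$ we have $(\nabla_ev)^2\le A_{n,e}^{-1}\int_n^{n+1}\cD_e\,dt$. Together with \eqref{time-osc} at both endpoints, this proves \eqref{grad}.
\end{proof}

Let $Q_r=[-r^2,0]\times B_r$ and $p=4(d+2)$.

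\begin{proposition}\label{prop-osc} For each $K<\infty$ there exist $\theta,\sigma\in(0,1)$ and $R_0$, depending only on $d$ and $K$, with this property. If $R\ge R_0$ is an integer, $w$ solves \eqref{lin} in $Q_{4R}$, and
\be\label{good}
\sum_{-16R^2\le n<0}\ \sum_{x\in B_{4R}}\Gamma_n(x)^p\le KR^{d+2},
\ee
then $\osc_{Q_{\sigma R}}w\le(1-\theta)\osc_{Q_{4R}}w$.
\end{proposition}

\begin{proof}
Constants may depend on $d$ and $K$, and $R$ is large. Normalize so that $0\le w\le1$ on $Q_{4R}$. For a set $E$ of pairs $(n,x)$ in the range of \eqref{good}, write $|E|=R^{-d-2}\#E$. Then \eqref{good} and H\"older's inequality give
\be\label{holder}
\Gamma_n(x)\le R^{1/2},\qquad\sum_E\Gamma_n(x)\le CR^{d+2}|E|^{1-1/p}.
\ee
We record a consequence of \eqref{grad}, \eqref{holder} and the Schwarz inequality. Fix a box $B\subset B_{2R}$ and a range of times $n$, and let $\sum'$ run over the pairs $(n,e)$ with $e\subset B$ and $(n,x)\in E$ for some $x\in e$. Then
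\be\label{L1}
{\sum}'\,|\nabla_ev(n)|\le C\bigl(R^{d+2}|E|^{1-1/p}\bigr)^{1/2}\Bigl(\sum_n\sum_{x\in B}D_n(x)\Bigr)^{1/2}.
\ee

\smallskip
\emph{Step 1. A fixed fraction of the sites stays away from the maximum.}
Let $\zeta$ equal $1$ on $B_R$ and decrease linearly to $0$ at $|x|_\infty=2R$. Let $\pi$ be the probability measure proportional to $\zeta^2$. Put $T_0=\lfloor\lambda R^2\rfloor$ with $\lambda\in(0,1)$ to be chosen. Replacing $w$ by $1-w$ if necessary, assume that $\pi\{w(-T_0,\cdot)\le\frac12\}\ge\frac12$.

Apply \eqref{en} and \eqref{holder} to $v=(w-\frac12)_+$. For $-T_0\le t\le0$,
\[
\pi\bigl(v(t,\cdot)^2\bigr)\le\tfrac18+C\lambda^{1-1/p}\le\tfrac9{64},
\]
where we now fix $\lambda=\lambda(d,K)$ small. Hence $\pi\{w(t,\cdot)>\frac{15}{16}\}\le\frac{36}{49}$, and
\be\label{step1}
\#\{x\in B_{2R}:w(t,x)\le\tfrac{15}{16}\}\ge R^d/4,\qquad-T_0\le t\le0.
\ee
In the rest of the proof, $(n,x)$ ranges over $-T_0\le n<0$ and $x\in B_{2R}$.

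\smallskip
\emph{Step 2. Few points come very close to the maximum.}
For $j\ge4$ let $k_j=1-2^{-j}$ and $v=2^j(w-k_j)_+\in[0,1]$. Apply Lemma \ref{lm-energy} to the solution $2^jw$. By \eqref{cacc} and \eqref{holder}, $\sum_{n,x}D_n(x)\le CR^d$, uniformly in $j$.

The function $g_n=v(n,\cdot)\wedge\frac12$ vanishes on the set in \eqref{step1}. So the $\ell^1$ Poincar\'e inequality on $B_{2R}$ gives
\[
\#\{x:w(n,x)\ge k_{j+1}\}\le2\sum_xg_n(x)\le CR\sum_{e\subset B_{2R}}|\nabla_eg_n|.
\]
Let $E_j=\{(n,x):k_j<w(n,x)<k_{j+1}\}$. The edges that touch $E_j$ are handled by \eqref{L1}. On any other edge with $\nabla_eg_n\neq0$ we have $|\nabla_eg_n|=\frac12\le2|\nabla_ev(n)|^2$. By \eqref{grad} and \eqref{holder}, these edges contribute at most $CR^{d+1/2}$ to $\sum_{n,e}|\nabla_eg_n|$. Therefore
\[
\bigl|\{(n,x):w(n,x)\ge k_{j+1}\}\bigr|\le C|E_j|^{1/4}+CR^{-1/2}.
\]
If $\bar w_n(x)>k_{j+2}$ but $w(n,x)<k_{j+1}$, then $v(\cdot,x)$ oscillates by at least $\frac14$ on $[n,n+1]$. By \eqref{time-osc} there are at most $CR^{d+1/2}$ such pairs.

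The sets $E_j$ are disjoint. Given $J$, some $j\in[4,J+3]$ therefore has $|E_j|\le C/J$. We conclude that
\be\label{step2}
\bigl|\{(n,x):\bar w_n(x)>k_{J+5}\}\bigr|\le CJ^{-1/4}+CR^{-1/2}.
\ee

\smallskip
\emph{Step 3. From small measure to a pointwise bound.}
The function $U=2^{J+5}(w-k_{J+5})$ solves \eqref{lin}, and $U\le1$. For $j\ge0$ with $2^j\le\sqrt R$, set
\[
h_j=\tfrac12(1-2^{-j}),\qquad r_j=\lfloor R(1+2^{-j})\rfloor,\qquad T_j=\lfloor\tfrac12T_0(1+2^{-j})\rfloor,
\]
\[
F_j=\{(n,x):-T_j\le n<0,\ x\in B_{r_j},\ \bar U_n(x)>h_j\},\qquad z_j=|F_j|.
\]
Then $z_0$ is the left side of \eqref{step2}. The constants in this step do not depend on $J$.

Let $v=(U-h_j)_+\le1$. By averaging, some integer $n_0\in[-T_j,-T_{j+1})$ satisfies $\sum_{B_{r_j}}v(n_0,x)^2\le C2^jR^dz_j$. Starting from $n_0$, \eqref{cacc} and \eqref{holder} give
\[
N:=\sup_{-T_{j+1}\le t\le0}\sum_{B_{r_{j+1}}}v(t,x)^2+\sum_{-T_{j+1}\le n<0}\sum_{B_{r_{j+1}}}D_n(x)\le C4^jR^dz_j^{1-1/p}.
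\]
Put $h=2^{-j-3}=\frac12(h_{j+1}-h_j)$. At a point $(n,x)\in F_{j+1}$, either $v(n,x)\ge h$, or $v(\cdot,x)$ oscillates by at least $h$ on $[n,n+1]$. By \eqref{time-osc}, the number of points of the second kind is at most
\be\label{kind2}
CR^{1/2}N/h^2\le C^{j+1}R^{d+2}\cdot R^{-1}z_j^{1-1/p}.
\ee
Let $S_n$ be the number of $x\in B_{r_{j+1}}$ with $v(n,x)\ge h$. Then $S_n\le N/h^2$. The $\ell^1$ Sobolev inequality on this box gives
\[
hS_n^{1-1/d}\le C\sum_{e\subset B_{r_{j+1}}}|\nabla_ev(n)|+CR^{-1}\sum_{x\in B_{r_{j+1}}}v(n,x).
\]
Only sites in $F_j$, and edges that touch $F_j$, contribute on the right. By \eqref{L1}, the sum of the right side over $-T_{j+1}\le n<0$ is at most $C2^jR^{d+1}z_j^{1-1/p}$. Hence
\be\label{kind1}
\sum_nS_n\le(N/h^2)^{1/d}\sum_nS_n^{1-1/d}\le C^{j+1}R^{d+2}z_j^{(1-1/p)(1+1/d)}.
\ee
If $z_j>0$, then $z_j\ge R^{-d-2}$, that is, $R^{-1}\le z_j^{1/(d+2)}$. Adding \eqref{kind2} and \eqref{kind1} and recalling $p=4(d+2)$, we obtain
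\[
z_{j+1}\le C_1^{\,j+1}z_j^{1+\epsilon},\qquad\epsilon=\frac1{2(d+2)},
\]
with $C_1=C_1(d,K)\ge1$. The numbers $y_j=C_1^{(j+1)/\epsilon+1/\epsilon^2}z_j$ then satisfy $y_{j+1}\le y_j^{1+\epsilon}$.

By \eqref{step2} we can fix $J=J(d,K)$ so that $y_0\le\frac12$ for all large $R$. Then $z_j\le2^{-(1+\epsilon)^j}$. This is below $R^{-d-2}$ for some $j=O(\log\log R)$, which lies in the permitted range. For that $j$ the set $F_j$ is empty, so $U\le\frac12$ on $[-\lfloor T_0/2\rfloor,0]\times B_R$. Thus $w\le1-2^{-J-6}$ there. The proposition follows with $\theta=2^{-J-6}$ and $\sigma=\sqrt\lambda/2$.
\end{proof}

\end{document}
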